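\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbD}{\mathbb D}\newcommand{\bbF}{\mathbb F}
\newcommand{\bbH}{\mathbb H}\newcommand{\bbM}{\mathbb M}\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}\newcommand{\calC}{\mathcal C}\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}\newcommand{\calH}{\mathcal H}\newcommand{\calK}{\mathcal K}
\newcommand{\calO}{\mathcal O}\newcommand{\calP}{\mathcal P}\newcommand{\calX}{\mathcal X}
\newcommand{\lie}{\mathfrak}\newcommand{\eps}{\varepsilon}
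\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\tr}{tr}

\title{Elliptic factors of abelian threefolds over arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that a non-isotrivial family of principally polarized abelian threefolds over a projective arithmetic surface, whose generic member has no extra endomorphisms, has non-simple fibres in infinitely many characteristics. Non-simple threefolds occur in codimension two, so a general such family should have no non-simple fibre in characteristic zero. Earlier theorems on exceptional reductions rest on special divisors. Ours follows from a bound, at every place, for local height pairings with special cycles of codimension two.
\end{abstract}

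\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Charles \cite{Charles} proved that any two elliptic curves over a number field become geometrically isogenous modulo infinitely many primes. His theorem is an instance of a general expectation. Inside an integral model of a Shimura variety, a horizontal subscheme should meet special cycles in infinitely many characteristics as soon as the dimensions add up, even if they fall short by one on the generic fibre.

This paper proves a case of that expectation in codimension two. The ambient space is the moduli space $\calA_3$ of principally polarized abelian threefolds, and the cycles parametrize threefolds containing an elliptic curve. As $\calA_3$ has no special divisors, the problem cannot be reduced to codimension one by imposing one condition at a time.

The main difficulty is that the base is now an arithmetic surface. A single prime lies under infinitely many of its closed points, and at each place the point of closest approach to a special cycle moves with the cycle. We control the first phenomenon by $p$-adic Hodge theory at the generic points of the special fibre, and the second by the determinant method.

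\subsection{Main results}\label{sec:main}
Let $X$ be a smooth, projective, geometrically connected curve over a number field $K$, let $\calX$ be a flat projective model of $X$ over $\calO_K$, and let $A\to\calX$ be a principally polarized abelian scheme of relative dimension three. We assume throughout that
\begin{equation}\label{eq:generic}
A_X\text{ is not isotrivial and its geometric generic fibre has endomorphism ring }\bbZ.
\end{equation}
Such families are plentiful. The boundary of the Satake compactification $\calA_3^*$ has relative dimension three over $\bbZ$, so by \cite{GLL} there are four integral Siegel modular forms with no common zero on it. After adding general cusp forms to them and choosing a general fifth form, one obtains a curve of the required kind.

\begin{theorem}\label{thm:main}
For infinitely many primes $p$ there is a point $b\in\calX(\overline\bbF_p)$ such that $A_b$ contains an elliptic curve.
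\end{theorem}

This is obvious if some fibre in characteristic zero contains an elliptic curve, so the case of interest is the one where
\begin{equation}\label{eq:simple}
A_x\text{ is simple for every }x\in X(\overline K).
\end{equation}
In this case we compare a global height with its local terms. Igusa \cite[Lemma 11]{Igusa} showed that the locus of products in $\calA_3(\bbC)$ is the common zero locus of two cusp forms $\chi_{18}$ and $\Sigma_{140}$, which have rational Fourier coefficients. Put $F_1=\chi_{18}^{70}$ and $F_2=\Sigma_{140}^9$. Both have weight $1260$.

For a prime $\ell$, let $X_\ell\to X$ be the \'etale cover parametrizing Lagrangian subgroups $G\subset A[\ell]$. Its degree is $\sigma_\ell=(\ell+1)(\ell^2+1)(\ell^3+1)$. The quotient $A'=A/G$ is principally polarized and has good reduction everywhere, so its Hodge line bundle $\omega'$ has a natural metric at every place $w$ of $K$. Under \eqref{eq:simple} the sections $F_i(A')$ have no common zero. On the complex or Berkovich analytification of $X_\ell$ at $w$, set
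\[
u_w=-\log\max_i\|F_i(A')\|_w,\qquad \nu_w=\mathrm{dd^c}\log\max_i|F_i(A')|,\qquad I_w(\ell)=\int u_w\,d\nu_w .
\]
Here $\nu_w$ is a positive measure of mass $\deg\omega'^{\,1260}$; see \cite{CL} for finite $w$. The function $u_w$ is the logarithmic factor in the standard Green current for the cycle $F_1=F_2=0$, and $I_w(\ell)$ controls the local height pairing of $X$ with the $\ell$-th Hecke translate of this cycle.

\begin{theorem}\label{thm:heights}
Assume \eqref{eq:simple}.
\begin{enumerate}[(a)]
\item For all $\ell$ in a set of primes of positive density,
\[
\sum_w [K_w:\bbQ_w]\,I_w(\ell)\gg\ell^6\log\ell .
\]
\item For every place $w$, summing over primes $\ell$, we have
\[
\sum_{M\le\ell\le2M}I_w(\ell)\ll_w\frac{M^7}{\sqrt{\log M}}\qquad(M\to\infty).
\]
\end{enumerate}
\end{theorem}

Part (a) is proved in Section \ref{sec:global}, and part (b) in three steps. In Section \ref{sec:padic} we show that special cycles of degree prime to $p$ stay at a positive $p$-adic distance from $X$ outside an affinoid contained in finitely many residue classes. In Section \ref{sec:clusters} we show that the points where $X$ comes extremely close to a special cycle of degree about $M$ form only $O(M^\eps)$ clusters, each near a threefold on which all the approximate elliptic curves become exact. In Section \ref{sec:liouville} we place a threefold with many elliptic curves on a special subvariety of small degree, and apply a Liouville inequality. Section \ref{sec:local} combines these estimates.

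The comparison of global and local heights along Hecke correspondences is due to Charles. It was extended to abelian surfaces and K3 surfaces by Shankar and Tang \cite{ST}, by Shankar, Shankar, Tang and Tayou \cite{SSTT}, and by Tayou \cite{Tayou}. In all of these works an arithmetic curve meets divisors. From \cite{SSTT} we take the idea of averaging over the degree, so that a height bound for one cycle limits the closeness of many. Related questions on products of modular curves, and on Hilbert modular surfaces in characteristic $p$, are studied in \cite{G,GHS}. The cohomology classes of our cycles are the subject of \cite{GGI}, and the form cutting out products in genus two is used in a related way in \cite{HP}. We know of no earlier result like Theorem \ref{thm:main} for a Shimura variety without special divisors.

Proposition \ref{prop:gap} is in the spirit of the Tate--Voloch conjecture \cite{TV}, and its use of first-order thickenings recalls Buium's \cite{Buium}. At an archimedean place, Proposition \ref{prop:clusters} is a variant of a theorem of Habegger \cite{Hab2}. Points lying exactly on $p$-adic analytic sets are counted in \cite{CCL,BK}. We need approximate points, and give one proof for all places.

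We do not remove the hypothesis that $\calX$ is projective, which corresponds to the good reduction hypothesis of \cite{SSTT}. The analogous question for a single abelian threefold over a number field also remains open.

\subsection{Notation and conventions}
Implied constants may depend on $A\to\calX$, on the place $w$ and on $\eps$. The letters $c$ and $C$ denote positive constants of the same kind, which may change between occurrences. We write $\bbC_w$ for a completed algebraic closure of $K_w$, and $h_F$ for the stable Faltings height. Arithmetic intersection numbers are divided by $[K:\bbQ]$.

A \emph{projector} is a self-adjoint idempotent of rank two on a symplectic space of dimension six. Projectors form a smooth variety of dimension $8$. The Lagrangian Grassmannian $\check\bbD$ has dimension $6$, and the Lagrangians stable under a projector $e$ form a subvariety $\bbD_e$ of dimension $4$. Hence the projectors stabilizing a given Lagrangian form a variety of dimension $6$.

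Let $v\colon E\to B$ be the inclusion of an elliptic curve in a principally polarized threefold, and let $v^\dagger$ be its adjoint. The \emph{degree} of $E$ is $m=v^\dagger v$. It is the least positive integer making the projector $e=vv^\dagger/m$ integral. We denote by $Z(m)\subset\calA_3^*$ the closure of the locus of threefolds containing an elliptic curve of degree $m$.

Finally, $\calH$ is the first de Rham homology of $A$, with its Gauss--Manin connection and Hodge subbundle $\calF$, and $\omega$ is the Hodge line bundle.

\section{Heights on Hecke correspondences}\label{sec:global}

Here we prove Theorem \ref{thm:heights}(a). We are free to enlarge $K$ and to replace $\calX$ by a model dominating it. We therefore assume that $K/\bbQ$ is Galois, that $\calX$ is semistable, and that $X$ has a $K$-point whose fibre $A_0$ has rational $31$-torsion. Let $\calP$ be the set of sufficiently large primes that split completely in $K$. The fibres of $\calX$ above these primes are smooth and geometrically irreducible.

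\subsection{Two consequences of the hypotheses}

\begin{lemma}\label{lem:dense}
At any point of $X$ with values in any extension of $K$, the formal period map to $\check\bbD$, obtained by writing $\calF$ in a horizontal basis, has Zariski dense image.
\end{lemma}
\begin{proof}
Density means that, for every $d$, the line $(\det\calF)^d$ and its derivatives generically span the $\mathrm{Sp}_6$-constituent of $\mathrm{Sym}^d\wedge^3\calH$ that contains it. This depends on neither the point nor the field, so we work over $\bbC$. By \eqref{eq:generic} and \cite{Ribet}, the generic Hodge group is $\mathrm{Sp}_6$. The connected algebraic monodromy group is normal in it \cite{Andre} and non-trivial, hence equal to it. The Zariski closure of the period image is stable under monodromy, so it is $\check\bbD$.
\end{proof}

\begin{lemma}\label{lem:rank}
At the generic point of a fibre of $\calX$ above $\ell\in\calP$, the $\ell$-rank of $A$ is at least two.
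\end{lemma}
\begin{proof}
By semicontinuity it suffices to treat the reduction of $A_0$, for which we use the argument of \cite[\S2]{Ogus}. Let $\alpha_1,\dots,\alpha_6$ be its Frobenius eigenvalues over $\bbF_\ell$, and let $a=\sum_{i<j}\alpha_i\alpha_j$. Then $|a|\le15\ell$, while $a\equiv15$ and $\ell\equiv1$ modulo $31$. If $\ell\mid a$, then $a=15\ell$. All the $\alpha_i$ are then the same square root of $\ell$, and their sum is not an integer. So $\ell\nmid a$, and two of the $\alpha_i$ are $\ell$-adic units.
\end{proof}

\subsection{The self-intersection of the Hodge bundle}
Take the closure of $X_\ell$ in the projective $\calX$-scheme of finite flat subgroups of $A[\ell]$, and resolve its singularities. This gives a regular model $\calX_\ell$ to which $G$ and $A'$ extend.

\begin{proposition}\label{prop:selfint}
For $\ell\in\calP$ we have $\overline\omega'^{\,2}\gg\ell^6\log\ell$.
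\end{proposition}
\begin{proof}
Let $d=\deg\omega_X>0$. The isogeny identifies $\omega'$ with $\omega(-D)$ for an effective divisor $D$ above $\ell$, and it scales the archimedean metrics by $\ell^{-3/2}$. Therefore
\begin{equation}\label{eq:selfint}
\overline\omega'^{\,2}=\sigma_\ell\,\overline\omega^2+3d\sigma_\ell\log\ell-D\cdot\omega-D\cdot\omega'.
\end{equation}
Fix a prime of $K$ above $\ell$, and write the fibre of $\calX_\ell$ there as $\sum m_\Gamma\Gamma$. The multiplicity of $\Gamma$ in $D$ is $m_\Gamma\gamma_\Gamma$, where $\gamma_\Gamma\in[0,3]$ is the degree of $G$ over the local ring of $\Gamma$. Recall from \cite{Fargues} that this degree is the valuation of the Fitting ideal of $\omega_G$, normalized so that $\ell$ has valuation one. It is additive in exact sequences and does not decrease under maps that are generically isomorphisms.

Consider the $\sigma_\ell$ subgroups $G$ over a valuation ring of $\overline{K(X)}$ centred at the generic point of the fibre of $\calX$. By the projection formula, for any function $\psi$,
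\begin{equation}\label{eq:proj}
\sum_\Gamma m_\Gamma\,\psi(\gamma_\Gamma)\deg(\omega|_\Gamma)=d\sum_G\psi(\deg G).
\end{equation}
By Lemma \ref{lem:rank}, $A[\ell^\infty]$ contains $T\simeq\mu_{\ell^\infty}^2$, and $T^\perp/T$ has height two and dimension one. Let $r(G)=\dim_{\bbF_\ell}(G\cap T)$, and let $G_0$ be the subgroup of order $\ell$ that $G$ induces in $T^\perp/T$. Then $\deg G\le r(G)+\deg G_0$.

The degrees of the $\ell+1$ possible groups $G_0$ sum to $1$. This is clear in the ordinary case. In the connected case, $\deg G_0$ is the sum of the valuations of the non-zero points of $G_0$ in a formal coordinate. Each $G_0$ arises equally often, only $O(\ell^4)$ groups have $r(G)\ge1$, and only $\ell+1$ have $r(G)=2$. Hence
\[
\sum_G\deg G\ll\ell^5,\qquad\#\{G:\deg G>2\}\le\ell+1.
\]
The first bound and \eqref{eq:proj} give $D\cdot\omega\ll\ell^5\log\ell$.

Now let $\Gamma$ be any component with $\gamma_\Gamma>2$. The module $\omega_G$ is killed by $\ell$, so it needs three generators. Thus $\Lie G=\Lie A$ at the generic point of $\Gamma$, and $G|_\Gamma$ is the kernel of Frobenius. It follows that $\omega'|_\Gamma=\omega^\ell|_\Gamma$. Since $\omega'$ is nef on the fibre, \eqref{eq:proj} gives
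\[
\sum_\Gamma m_\Gamma\gamma_\Gamma\deg(\omega'|_\Gamma)\le2d\sigma_\ell+3d\ell(\ell+1).
\]
So $D\cdot\omega'\le(2+o(1))d\sigma_\ell\log\ell$, and the claim follows from \eqref{eq:selfint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heights}(a)]
Let $\overline L=\overline\omega'^{\,1260}$. Let $\overline L_0$ be the same bundle with the metrics for which $\max_i\|F_i\|=1$. It is the pullback of the canonically metrized $\calO(1)$ under $(F_1:F_2)\colon X_\ell\to\bbP^1$, so $\overline L_0^2=0$. As $\overline L-\overline L_0$ has trivial underlying bundle, the local Hodge index theorem gives $(\overline L-\overline L_0)^2\le0$. Hence
\[
\overline L^2\le2\,(\overline L-\overline L_0)\cdot\overline L_0=\frac2{[K:\bbQ]}\sum_w[K_w:\bbQ_w]\,I_w(\ell).\qedhere
\]
\end{proof}

\section{Special cycles near the generic points of a special fibre}\label{sec:padic}

In this section $w$ is a place above a prime $p$. We make no assumption on $p$, or on the Newton polygons or monodromy of $A$ in characteristic $p$.

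\subsection{A distance bound}
For $b\in\calX(\overline\bbF_p)$ above $w$, let $]b[\,\subset X(\bbC_p)$ be its tube, and let $\calC_b$ be the compact set of projectors in $\End(A_b)\otimes\bbZ_p$. Each $e\in\calC_b$ splits the polarized group $A_b[p^\infty]$ into factors of heights two and four. In the deformation space of $A_b$, the locus to which $e$ lifts is the product of the deformation spaces of these factors. It is formally smooth of codimension two, so it is defined by two equations $f_1,f_2$. We set $d_e=\max(|f_1|,|f_2|)$ on $]b[$.

\begin{proposition}\label{prop:gap}
There are finitely many affinoids, each contained in a tube, and a constant $c>0$ with the following property. For every $b$, every $e\in\calC_b$ and every $x\in\,]b[$ outside these affinoids, we have $d_e(x)\ge c$.
\end{proposition}

\subsection{A line of Hodge--Tate splittings}\label{sec:HT}
Let $\calK$ be the completion of $K(X)$ at a generic point of the fibre above $w$. Let $\mathbf C$ be a complete algebraically closed extension of $\calK$, let $x\in\calX(\calO_{\mathbf C})$ be the tautological point, and let $V=V_p(A_x)$. Put $B^+=B_{\mathrm{dR}}^+(\mathbf C)$ and $\xi=p-[p^\flat]$.

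The covariant Dieudonn\'e crystal of $A_x[p^\infty]$ gives a free $B^+$-module $\bbM$ with $\xi\bbM\subset V\otimes B^+\subset\bbM$, functorially in the $p$-divisible group. For each lift $\tilde x\in X(B^+)$ of $x$, the comparison theorem \cite{Faltings,Scholze} gives
\[
\bbM=\tilde x^*\calH,\qquad V\otimes B^+=\xi\bbM+\tilde x^*\calF .
\]
The images of the two summands decompose $V_{\mathbf C}$ as $P\oplus Q_{\tilde x}$, where $P$ is the Hodge--Tate filtration. The complement $Q_{\tilde x}$ depends only on $\tilde x$ modulo $\xi^2$. Adding $a\xi$ to a local coordinate of $\tilde x$ replaces it by $(1+a\theta)Q_{\tilde x}$, where
\[
\theta\in\lie u:=\lie{sp}(V_{\mathbf C})\cap\Hom(V_{\mathbf C}/P,P)
\]
is the Kodaira--Spencer map.

We also use the functor $D=D_{\mathrm{dR}}$ for the field $\calK$ \cite{Brinon}. On the Tannakian category generated by $V$, it is an exact tensor functor to $\calK$-vector spaces with connection, it is exact for the Hodge filtration, and $D(V)=\calH_\calK$. For $V'$ in this category, the graded pieces of the Hodge--Tate filtration of $V'_{\mathbf C}$ are the spaces $\gr^iD(V')\otimes\mathbf C(-i)$.

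\begin{lemma}\label{lem:sen}
Let $e\in\End(V)$ be a projector preserving $P$. Then $e$ does not commute with $\theta$, and it preserves none of the spaces $Q_{\tilde x}$.
\end{lemma}
\begin{proof}
Let $\mathbf H$ be the Zariski closure of the image of $\mathrm{Gal}(\overline\calK/\calK)$ in $\mathrm{GSp}(V)$, and let $\lie h$ be its Lie algebra. We first show that $\lie u\subset\lie h_{\mathbf C}$. (That $\theta\in\lie h_{\mathbf C}$ is part of Sen theory for imperfect residue fields \cite{Ohkubo}.)

Taylor expansion $\calK\to\overline\calK[[t]]$ trivializes the connections. The Hodge filtration then becomes an exact tensor filtration on the representations of $\mathbf H$, with coefficients in $\overline\calK[[t]]$. Such a filtration is split by a cocharacter \cite{Ziegler}, and a cocharacter over $\overline\calK[[t]]$ is conjugate to a constant one. So the formal period map lies in one $\mathbf H$-orbit, which is open by Lemma \ref{lem:dense}. Thus $\dim\gr^{-1}D(\lie h)=6$. The corresponding step of the Hodge--Tate filtration of $\lie h_{\mathbf C}$ lies in $\lie u$, and therefore equals $\lie u$.

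For $e'\in\End(V_{\mathbf C})$ preserving $P$, let $o(e')\in\Hom(V_{\mathbf C}/P,P)$ be its off-diagonal block with respect to some $Q_{\tilde x}$. Changing $\tilde x$ changes $o(e')$ by a multiple of $[\theta,e']$. Hence the Zariski closed condition
\begin{equation}\label{eq:wedge}
e'P\subset P,\qquad o(e')\wedge[\theta,e']=0
\end{equation}
does not depend on $\tilde x$. It is defined over the completion of $\overline\calK$, and it is stable under the semilinear Galois action.

Suppose the lemma fails for $e$. Then $e$ satisfies \eqref{eq:wedge}. Because $e$ is $\bbQ_p$-rational, so do its conjugates under the Galois image, and hence under $\mathbf H(\mathbf C)\supset1+\lie u$. Conjugation by $1+y$ adds $[y,e]$ to $o(e)$ and leaves $[\theta,e]$ unchanged. So $[y,e]\wedge[\theta,e]=0$ for all $y\in\lie u$. The space $[\lie u,e]$ has dimension two, the codimension of $\bbD_e$, and we conclude that $[\theta,e]=0$.

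Let $V'\subset\End(V)$ be the span of the Galois conjugates of $e$. Its elements preserve $P$ and commute with $\theta$. Thus the map $\gr^0D(V')\to\gr^{-1}D(V')$ induced by the connection vanishes, and $\mathrm{Fil}^0D(V')$ is horizontal. Its horizontal sections stabilize every Lagrangian in the period image, so they are scalars by Lemma \ref{lem:dense}. But the image of $e$ in $\gr^0D(V')\otimes\mathbf C$ is not scalar.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}
If the proposition is false, there are $x_j\in\,]b_j[$ and $e_j\in\calC_{b_j}$ with $d_{e_j}(x_j)\to0$, such that $x_j$ eventually leaves any given affinoid in any given tube.

\subsubsection{}
Let $\calO$ be the ring of integers of the completed maximal unramified extension of $K_w$. The completed local ring of $\calX_\calO$ at $b_j$ is $\calO[[s,t]]/(g)$, with $g=s$ or $g=st-\varpi$ for some $\varpi\in\calO$. The derivation $\partial=g_s\partial_t-g_t\partial_s$ generates the dual of the dualizing sheaf, and $\partial f$ is the Jacobian of $(g,f)$. Let $f_1,f_2$ be the equations attached to $e_j$. After passing to a subsequence and renumbering, we are in one of two cases.

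\emph{Case 1: both $\partial f_i(x_j)$ tend to zero.} Put $\mathsf R=\calO_{\bbC_p}[\epsilon]/(\epsilon^2)$ and $\tilde x_j=x_j+\epsilon\partial\in\calX(\mathsf R)$.

\emph{Case 2: $|\partial f_1(x_j)|\gg1$.} By Hensel's lemma we can move $x_j$ by a distance tending to zero so that $f_1(x_j)=0$. Its coordinates $z_1,z_2$ then generate a finite extension $L$ of $\calO[1/p]$, and still $f_2(x_j)\to0$.

We claim that $\partial f_1(x_j)$ kills $\Omega_{\calO_L/\calO}$. In $\calO_L\otimes_\calO\calO_L$, the equations $g=f_1=0$ give two linear relations between the elements $z_i\otimes1-1\otimes z_i$. The determinant of these relations kills both elements. The tensor product is torsion-free and the $z_i$ generate $L$, so the determinant kills the whole kernel of the multiplication map. Its image under that map is $\partial f_1(x_j)$, which proves the claim. Hence $\Omega_{\calO_L/W(\overline\bbF_p)}$ is killed by a power $p^a$ independent of $j$.

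Let $\mathsf A_2=W(\calO_{\bbC_p}^\flat)/\xi^2$. The field $L$ embeds canonically in $\mathsf A_2[1/p]$. Comparing an element of $\calO_L$ with any lift of it to $\mathsf A_2$ defines a $W(\overline\bbF_p)$-derivation $\calO_L\to\xi\bbC_p/\xi\calO_{\bbC_p}$ (cf.\ \cite{Fontaine}). It is killed by $p^a$, so
\[
\calO_L\subset\mathsf R:=\mathsf A_2+p^{-a}\xi\calO_{\bbC_p}.
\]
Let $\tilde x_j\in\calX(\mathsf R)$ be the image of $x_j\in\calX(\calO_L)$.

In both cases $\mathsf R$ is independent of $j$, and $e_j$ lifts to $A_{\tilde x_j}[p^\infty]$ modulo $p^{n_j}$ with $n_j\to\infty$.

\subsubsection{}
Fix a non-principal ultrafilter, and write $\mathsf S^\natural$ for the $p$-adic completion of the ultrapower of a ring $\mathsf S$. Then $\mathbf C=\calO_{\bbC_p}^\natural[1/p]$ is complete and algebraically closed, and the $x_j$ define a point $x\in\calX(\calO_{\mathbf C})$. If $x$ reduced to a closed point of $\calX$, almost all $x_j$ would lie in one affinoid of one tube. So $x$ reduces to a generic point of the special fibre, and we are in the setting of Section \ref{sec:HT}.

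Endomorphisms of $A[p^r]$ are parametrized by a scheme of finite presentation. Hence the $\tilde x_j$ and $e_j$ define a lift $\tilde x\in\calX(\mathsf R^\natural)$ and a projector $e$ of $A_{\tilde x}[p^\infty]$. This projector acts on $V$, preserves $P$, and preserves the Hodge filtration at $\tilde x$.

In Case 1, $\tilde x$ gives a non-zero tangent vector at $x$, so $e$ commutes with $\theta$. In Case 2, the universal property of $W((\calO_{\bbC_p}^\natural)^\flat)/\xi^2$ among $p$-complete square-zero thickenings \cite{Fontaine} gives a map from this ring to $\mathsf A_2^\natural$. The map is an isomorphism, because both rings are extensions of $\calO^\natural_{\bbC_p}$ by the free module on $\xi$. Thus $\tilde x$ defines a lift of $x$ to $B^+/\xi^2$, and $e$ preserves $Q_{\tilde x}$. Both conclusions contradict Lemma \ref{lem:sen}. \qed

\section{Rational projectors near a period curve}\label{sec:clusters}

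Now let $w$ be any place. We describe special cycles near $X$ by equations that are linear in a projector, and we study the projectors for which these equations are nearly satisfied.

\subsection{Charts}
A \emph{chart} is a closed coordinate disc $\Delta\subset X(\bbC_w)$ inside a larger concentric closed disc $\Delta^+$. If $w$ is archimedean, the radii are $1$ and $10$. If $w\mid p$, we require that $\Delta^+$ lie in a tube $]b[$. In both cases $\calH$ is trivialized on $\Delta^+$ by a space $\bbH$ of horizontal sections (by \cite{BO} when $w\mid p$), and we have a period map $\pi\colon\Delta^+\to\check\bbD$. We attach to the chart a ring $R$ acting on $\bbH$, a compact set $\calC$ of projectors, and functions $d_e$.
\begin{itemize}
\item If $w\mid p$, then $R=\End(A_b)$, $\calC=\calC_b$, and $d_e$ is as in Section \ref{sec:padic}.
\item If $w$ is archimedean, then $R=\End(\Lambda)$, where $\Lambda$ is the homology lattice. For a real projector $e$, we let $d_e(t)$ be the invariant distance in the Siegel space from $\pi(t)$ to $\bbD_e$. The set $\calC$ consists of those $e$ with $d_e\le1$ somewhere on $\Delta^+$.
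\end{itemize}
These data are defined over a local field $k\subset\bbC_w$. Let $s_e(t)\colon\pi(t)\to\bbH/\pi(t)$ be the map induced by $e$, written as a matrix. It is linear in $e$ and analytic in $t$, and $|s_e|\ll d_e$ for $e\in\calC$. For $w\mid p$ this inequality holds on any affinoid in the tube.

\begin{lemma}\label{lem:charts}
\begin{enumerate}[(a)]
\item After enlarging $k$, there is an integer $J$ such that each $e\in\calC$ admits a set $T_e\subset\Delta^+\cap k$ of at most $J$ points with
\[
|s_e(t)|\gg\min(1,\dist(t,T_e))^J\qquad(t\in\Delta).
\]
\item If $w\mid p$, there are finitely many charts outside of which $d_e\gg1$, uniformly in $b$ and $e\in\calC_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:dense}, no $s_e$ vanishes on an open set. Part (a) follows from Weierstrass preparation and the compactness of $\calC$, since $k$ has finitely many extensions of bounded degree. For (b) it suffices to consider one of the affinoids in Proposition \ref{prop:gap}. Given $e$, surround the finitely many zeros of $s_e$ on it by charts. Outside these charts, $|s_{e'}|\gg1$ for all $e'$ near $e$. Now use compactness again.
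\end{proof}

If $w$ is archimedean, we instead choose finitely many charts covering $X(\bbC)$. Fix one chart. The \emph{degree} of a projector $e\in R_\bbQ$ is the least $m\ge1$ with $me\in R$. Let $\calE(M)$ be the set of $e\in\calC\cap R_\bbQ$ whose degree is a prime in $[M,2M]$, and put
\[
\mu(e)=\sup_{t\in\Delta}\log(1/d_e(t)).
\]
The set $\calE(M)$ is bounded in $R_\bbR$ independently of $M$. For $w\mid p$ this follows from the positivity of the Rosati involution.

\subsection{Moderate proximity}

\begin{lemma}\label{lem:moderate}
For $n\ge0$, we have $\#\{e\in\calE(M):\mu(e)>n\}\ll M^6\log M\,(\exp(-cn)+M^{-c})$.
\end{lemma}
\begin{proof}
Let $w$ be archimedean, and put $r=\exp(-n)$. The projector $e$ is determined by a reduced basis $v_1,v_2$ of $\Lambda\cap e\Lambda_\bbQ$. This lattice has covolume $O(M)$, so $|v_1|\ll M^{1/2}$ and $|v_2|\ll T:=M/|v_1|$. If $\mu(e)>n$, then for some $t\in\Delta$ the vector $v_2$ is within $O(rT)$ of the line spanned by $v_1$ for the complex structure at $t$. These lines sweep out a set with four real Lipschitz parameters in $\bbR^6$. Given $v_1$, there are therefore $O(T^4(1+rT)^2)$ choices for $v_2$. The sum over $v_1$ is $O(M^6\log M\,(r^2+M^{-1}))$.

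Let $w\mid p$. The elliptic curves in $A_b$ are defined over a fixed finite field, so we may fix their isomorphism class $E$. We count $v\in\Hom(E,A_b)$ with $v^\dagger v\le2M$ prime to $p$. If $A_b$ is not supersingular, this lattice has rank at most $8$ and there are $O(M^4)$ such $v$.

Otherwise the rank is $12$, and $v\mapsto e_v=vv^\dagger/v^\dagger v$ is a submersion to the variety of projectors. The germ of $\{(v,t):s_{e_v}(t)=0\}$ at any point has dimension $11$ and is finite over the $v$-space. So its ideal contains a non-zero analytic function $\phi(v)$, and locally $|\phi(v)|\ll|s_{e_v}(t)|$. By Lemma \ref{lem:charts}(a) and compactness, $\mu(e_v)>n$ forces $|\phi(v)|\ll\exp(-n/J)$ for one of finitely many such functions, each defined on a small ball. By Weierstrass preparation, the set $|\phi|\le|p|^j$ meets $O(p^{(12-c)j})$ classes modulo $p^j$. Each class contains $O(M^6p^{-12j})$ of our vectors when $p^j\le M^{1/2}$. The bound follows.
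\end{proof}

\subsection{Extreme proximity}

\begin{proposition}\label{prop:clusters}
For every $\eps>0$ there is $C$ such that the following holds for $M\ge C$ and $n\ge C\log M$. The set of $t\in\Delta^+\cap k$ with $|s_e(t)|\le\exp(-n)$ for some $e\in\calE(M)$ is covered by $CM^\eps$ discs of radius $\exp(-n/C)$.
\end{proposition}

The proof occupies the rest of this subsection. Use a basis of $R$ to regard $e$ as a point of $\bbQ^N\subset k^N$.

\subsubsection{}\label{sec:ultra}
Suppose that for each $j$ the statement fails with $C=j$, for some $M_j$ and $n_j$. Then there are more than $jM_j^\eps$ pairs $(e,t)$ as in the statement whose coordinates $t$ are $\exp(-n_j/j)$-separated. For a small fixed $\eps'>0$, the pigeonhole principle puts $\gg j$ of them in one ball of radius $\rho_j=M_j^{-\eps'}$.

Pass to an ultrapower of $k$. Call $a=(a_j)$ \emph{moderate} if $\log|a_j|\le\lambda n_j/j$ for some real $\lambda$ and almost all $j$, and \emph{negligible} if this holds for every real $\lambda$. The moderate elements form a valuation ring whose maximal ideal consists of the negligible ones. Let $\tilde k$ be its residue field. We obtain an infinite sequence of pairs $z_i=(e_i,t_i)$ in a ball of infinitesimal radius $\rho=M^{-\eps'}$. In $\tilde k$, the $t_i$ are distinct and $s_{e_i}(t_i)=0$. We centre our coordinates at the common standard part of the $z_i$.

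\subsubsection{}
Let $\calO_d\subset\tilde k[[u_1,\dots,u_d]]$ be the ring of series $\phi(a,u)$, where $\phi$ is a convergent power series over $k$ and $a$ is a finite tuple of infinitesimals. We use a device from \cite{DD}. Write $\phi=\sum\phi_\alpha(a)u^\alpha$, and choose $D$ such that the $\phi_\alpha$ with $|\alpha|\le D$ generate the ideal of all the $\phi_\alpha$. By faithful flatness of completion,
\[
\phi=\sum_{|\alpha|\le D}\phi_\alpha(a)\,(u^\alpha+\psi_\alpha(a,u))
\]
with $\psi_\alpha$ convergent and of order greater than $D$ in $u$. This shows that evaluation of elements of $\calO_d$ at infinitesimal points is well defined. On dividing by the largest $\phi_\alpha(a)$, it also shows that every non-zero element is a scalar multiple of a series $\phi'(a',u)$ with $\phi'(0,u)\ne0$. After a $\bbQ$-linear change of the variables $u$, Weierstrass division by $\phi'$ is therefore available.

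Fix a non-principal ultrafilter on the indices $i$. Let $\lie p\subset\calO_{N+1}$ be the prime ideal of series vanishing at almost all $z_i$. It contains the entries of $s_e(t)$, one of which is regular in $t$ by Lemma \ref{lem:dense}. We eliminate $t$ by Weierstrass division, and then continue among the coordinates of $e$. After a $\bbQ$-linear change of these coordinates, $\calO_{N+1}/\lie p$ becomes a finite extension of $\calO_d$, where $u_1,\dots,u_d$ are coordinates of $e$. Let $\mathbf F$ be its fraction field. Since the $t_i$ are distinct, $t\in\mathbf F$ is transcendental over $\tilde k$. In particular $d\ge1$.

\subsubsection{}
We claim that every coordinate $y$ of $e$ is algebraic over $\tilde k(u)$. This is the determinant argument of \cite{BP}. The element $y$ satisfies a monic equation over $\calO_d$, of degree $q$ say, at all $z_i$ with $i$ in some set $I$ of the ultrafilter. Evaluate the $L=\binom{D+d+1}{d+1}$ monomials of degree at most $D$ in $(u,y)$ at any $L$ of these points. The resulting determinant does not depend on the centring, so it is rational with denominator $O(M^{LD})$.

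On the other hand, up to a negligible error each monomial is a polynomial of degree less than $q$ in $y$ with coefficients in $\calO_d$. Expand these coefficients around $u(z_1)$. There are $O(r^{d-1})$ terms of order $r$, and each is $O(\rho^r)$. So for large $D$ the determinant is $O(\rho^{\kappa L^{1+1/d}})$, with $\kappa>0$ independent of $D$. As $L^{1/d}/D\to\infty$, all these determinants vanish once $D$ is large. Hence one non-zero polynomial in $(u,y)$ over $\tilde k$ vanishes at every $z_i$ with $i\in I$, proving the claim.

\subsubsection{}
The derivations $\partial/\partial u_1,\dots,\partial/\partial u_d$ extend to $\mathbf F$, and the extensions satisfy the chain rule on $\calO_{N+1}$. Indeed, dividing by the squares of monic equations for the remaining variables reduces the chain rule to the case of polynomials over $\calO_d$. The common constants of these derivations are algebraic over $\tilde k$. So one of them, say $\partial$, has $\partial t\ne0$. Let $\mathbf F_0$ be its field of constants.

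By the claim, $e$ has transcendence degree at most $1$ over $\mathbf F_0$. Since $\pi(t)\in\bbD_e$, the point $\pi(t)$ has transcendence degree at most $5$ over $\mathbf F_0$. But by Lemma \ref{lem:dense}, any finite set of monomials in six affine coordinates of $\pi$ has a non-zero Wronskian in the ring $k\{t\}$ of convergent series. This ring embeds in $\mathbf F$, compatibly with $(\partial t)^{-1}\partial$. The six coordinates are therefore algebraically independent over $\mathbf F_0$. This contradiction proves Proposition \ref{prop:clusters}. \qed

\subsection{From approximate to exact elliptic curves}

\begin{lemma}\label{lem:exact}
There is $C$ such that the following holds for $M\ge C$ and $n\ge C\log M$. Given $t\in\Delta$, some Lagrangian within $\exp(-n/C)$ of $\pi(t)$ is stable under every $e\in\calE(M)$ with $|s_e(t)|\le\exp(-n)$.
\end{lemma}
\begin{proof}
It suffices to treat at most $36$ such $e$, spanning the others. The semisimple algebra with involution $R_\bbQ$ has only finitely many symplectic modules of dimension six over $\bbC_w$. So in a suitable basis of $\bbH$, the action of $R$ and the symplectic form are defined over a number field $k_0$.

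Take counterexamples for $C=j$ and argue as in Section \ref{sec:ultra}, with $\bbC_w$ in place of $k$. The valuation ring of moderate elements is henselian of residue characteristic zero. It contains the field of sequences in $k_0$ of logarithmic height $O(\log M_j)$, over which our equations are defined. A maximal subfield containing this field maps isomorphically to the residue field. The residue of $\pi(t)$ satisfies the equations, and its lift to the subfield is an exact solution at negligible distance from $\pi(t)$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:clusters}
For every $\eps>0$ there is $C$ such that, for $M\ge C$ and $n\ge C\log M$, the set $\{e\in\calE(M):\mu(e)>n\}$ is a union of $O(M^\eps)$ classes with the following property. For each class there is a principally polarized threefold $B$ over $\bbC_w$, within $\exp(-n/C)$ of a point of $X$, on which the members of the class define distinct elliptic curves of the same degrees.
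\end{corollary}
\begin{proof}
Choose $t_e\in\Delta$ with $d_e(t_e)\le\exp(-n)$. By Lemma \ref{lem:charts}(a), it is within $O(\exp(-n/J))$ of a point of $T_e$, at which $|s_e|\ll\exp(-n/J)$. Proposition \ref{prop:clusters} sorts these points into $O(M^\eps)$ classes. For each class we obtain one $t\in\Delta$ with $d_e(t)\le\exp(-cn)$ for all its members. Lemma \ref{lem:exact} then gives a nearby Lagrangian stable under all of them.

If $w$ is archimedean, this Lagrangian is the period point of $B$. If $w\mid p$, each $\deg(e)\,e$ is an endomorphism of $A_t$ modulo $p^r$ for some $r\gg n$, and the Lagrangian is congruent to the Hodge filtration modulo $p^r$. Grothendieck--Messing theory gives a lift $B$ of $A_t$ modulo $p^r$ to which the polarization and all these endomorphisms extend.
\end{proof}

\section{Abelian threefolds with many elliptic curves}\label{sec:liouville}

From now on we assume \eqref{eq:simple}. We bound the product of the size and the depth of each class in Corollary \ref{cor:clusters}.

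\subsection{A Liouville inequality}
Embed $\calA_3^*$ in a projective space by modular forms, so that the image of $X$ is cut out in $\calA_3^*$ by linear forms $L_1,\dots,L_r$ over $K$.

\begin{lemma}\label{lem:liouville}
Let $Y\subset\calA_3^*$ be closed, equidimensional, defined over $\bbQ$ and disjoint from the image of $X$. Let $H\ge1$, and suppose that the algebraic points of $Y\cap\calA_3$ with $h_F\le H$ are Zariski dense in $Y$. Then $-\log\dist_w(X,Y)\ll H\deg Y$.
\end{lemma}
\begin{proof}
By the comparison of $h_F$ with the Weil height and Zhang's inequality \cite[Thm.~5.2]{Zhang}, the Chow form $\Phi$ of $Y$ has height $O(H\deg Y)$. Substitute generic linear combinations of the $L_i$ into $\Phi$. The resulting polynomial $\Psi$ is non-zero, since the $L_i$ have no common zero on $Y$. At each place $v$ we have $\|\Psi\|_v\le C_v^{\deg Y}\|\Phi\|_v$, with $C_v=1$ for almost all $v$.

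If $y\in Y(\bbC_w)$ is within $\eta$ of $X$, a change of size $O(\eta)$ makes all the $L_i$ vanish at $y$, and hence makes $\Psi$ vanish. So $\|\Psi\|_w\le\eta\,C^{\deg Y}\|\Phi\|_w$. The product formula gives the lemma.
\end{proof}

For $Y=Z(m)$ we have
\begin{equation}\label{eq:Zm}
\deg Z(m)\ll m^5,\qquad H\ll\log2m .
\end{equation}
Indeed, $Z(m)$ is uniformized by a subgroup of index at most $|\mathrm{SL}_2(\bbZ/m)|$ in the product of $\mathrm{SL}_2(\bbZ)$ and the paramodular group of level $m$, and the latter has covolume $O(m^2)$. Moreover, $Z(m)$ is a component of a Hecke translate of $Z(1)$ by isogenies of degree $m^3$, and points of bounded height are dense in $Z(1)$.

\subsection{Special subvarieties of small degree}
We use two facts from the theory of complex multiplication. Suppose that an imaginary quadratic order of discriminant $-D$ acts on a polarized abelian variety, by scalars on its Lie algebra. Then the number of Galois conjugates of the polarized variety is at most twice the class number of the order, hence $O(D^{1/2+\eps})$. Also, an elliptic curve with such an action has $h_F\ll D^\eps$; see \cite{Hab1}.

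\begin{proposition}\label{prop:many}
Let $M$ be large. Suppose that a principally polarized complex threefold $B$ contains $N\ge M^{99/100}$ elliptic curves of prime degrees in $[M,2M]$, and put $\vartheta=(M^{1/7}/N)^{1/5}$. Then $B$ lies on a variety $Y$ as in Lemma \ref{lem:liouville} with $H\deg Y\ll M^{6+\eps}\vartheta^6$.
\end{proposition}
\begin{proof}
Let $v_i\colon E_i\to B$ be the curves, $m_i$ their degrees, and $w_i\in\Lie E_i$ unit vectors for the Hermitian form of the polarization. Put $c_{ij}=|\langle w_i,w_j\rangle|^2$, so that
\[
\deg(v_j^\dagger v_i)=m_im_jc_{ij}.
\]
The points $([w_i],m_i/M)$ lie in $\bbP^2(\bbC)\times[1,2]$, which has real dimension five. We keep only $\gg M^{1/7}$ of the curves, whose points lie in a set of diameter $\vartheta$. In particular all $c_{ij}$ are non-zero. Call a triple \emph{real} if $\langle w_i,w_j\rangle\langle w_j,w_k\rangle\langle w_k,w_i\rangle$ is real. In general the imaginary part of this number is $O(\vartheta^2)$. In each of the three cases below, $Y\cap\calA_3$ consists of non-simple threefolds, so $Y$ is disjoint from $X$.

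\emph{Case 1: all triples are real.} The maps $u_i=v_iv_i^\dagger v_1\colon E_1\to B$ satisfy $u_j^\dagger u_i\in\bbZ$. So they span a rational quadratic space $W$, and $H_1(E_1,\bbQ)\otimes W$ embeds in $H_1(B,\bbQ)$. Thus $\dim W\le3$. Identify $H_1(E_i,\bbZ)$ with the lattice $\Lambda_i=u_i^{-1}H_1(B,\bbZ)$ in $H_1(E_1,\bbQ)$. A basis of $W$ chosen among the $u_i$ gives a map $E_1^{\dim W}\to B$ with kernel of order $\kappa\le M^{C}$. At primes not dividing $\kappa$, all the $\Lambda_i$ are homothetic.

Let $q$ be a prime dividing $\kappa$, and view the $\Lambda_i$ as vertices in the tree of $\mathrm{PGL}_2(\bbQ_q)$. The map $v_j^\dagger v_i\colon\Lambda_i\to\Lambda_j$ is a rational scalar. So if the two vertices are at distance $r$, then $q^r$ divides $m_im_jc_{ij}$.

If $m_i=m_j=q$ and $i\ne j$, this integer is less than $q^2$. The curves of degree $q$ therefore occupy at most two vertices. The other curves occupy at most three. Indeed, four of them at distinct vertices would have $c_{ij}\in q\bbZ_q$ for $i\ne j$. The Gram matrix of the normalized vectors $u_i$ would be congruent to the identity modulo a prime above $q$, contradicting $\dim W\le3$.

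So there are at most five vertices for each $q\mid\kappa$, and hence $O(M^\eps)$ homothety classes of lattices $\Lambda_i$. Two of the curves can thus be identified by a homothety, and we choose its sign so that the integer $v_j^\dagger v_i$ is positive. The image of $v_i-v_j$ is an elliptic curve of degree
\[
m\le m_i+m_j-2\sqrt{m_im_jc_{ij}}\ll M\vartheta^2.
\]
We take $Y=Z(m)$ and use \eqref{eq:Zm}.

\emph{Case 2: some triple is not real, and the curves generate $B$.} There is a non-real triple with linearly independent $w_i$. For if a non-real triple spans only a plane, choose a fourth vector outside the plane. The argument of the triple product is the sum of the arguments for the three triples containing this vector, so one of those is not real.

Number such a triple $1,2,3$. The isogeny $E_1\times E_2\times E_3\to B$ has degree
\[
\kappa=m_1m_2m_3\det(\langle w_i,w_j\rangle)\ll M^3\vartheta^4.
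\]
The cyclic compositions of the maps $v_j^\dagger v_i$ act on all three curves by the same scalar $\alpha$, and $0<|\mathrm{Im}\,\alpha|\ll M^3\vartheta^2$. So $\bbZ[\kappa\alpha]$ acts on $B$ by scalars, and its discriminant satisfies $D^{1/2}\ll M^6\vartheta^6$. Also $h_F(B)\ll M^\eps$. We take for $Y$ the Galois orbit of $B$.

\emph{Case 3: some triple is not real, and the curves generate a surface $S$.} Then $S$ has Picard number four. Let $D$ be the absolute discriminant of $\mathrm{NS}(S)$. By \cite{SM}, $S$ is a product of elliptic curves with multiplication by the order of discriminant $-D$.

The induced polarization of $S$ has type $(1,\delta)$, where $\delta$ is the degree of the complementary elliptic curve. Varying that curve and its gluing to $S$ gives a curve through $B$. It is an image of the modular curve of full level $\delta$, so it has degree $O(\delta^3)$. Let $Y$ be the union of its Galois conjugates. Then $\deg Y\ll\delta^3D^{1/2+\eps}$ and $H\ll D^\eps+\log\delta$. It remains to show that
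\begin{equation}\label{eq:case3}
\delta^3D^{1/2}\ll M^6\vartheta^6.
\end{equation}

Identify $\mathrm{NS}(S)_\bbR$ with the self-adjoint operators on $\Lie S$. The polarization is $1$, the intersection form is $\delta(\tr a\tr a'-\tr aa')$, and $[E_i]=(m_i/\delta)(1-e_i)$, where $e_i$ is the projection onto $w_i$. The traceless parts of the $e_i$ are points $n_i$ in a cap of radius $O(\vartheta)$ on a sphere in $\bbR^3$. A triple is real exactly when its $n_i$ are linearly dependent. Since $E_i\cdot E_j\ge1$ for $i\neq j$, we have
\begin{equation}\label{eq:delta}
\delta\ll M^2|n_i-n_j|^2.
\end{equation}
If four of the $n_i$ are not coplanar, they span a tetrahedron of volume $O(\vartheta^4)$. The discriminant of the four classes $[E_i]$ then gives $D^{1/2}\ll\delta^2(M/\delta)^4\vartheta^4$. Together with \eqref{eq:delta}, this proves \eqref{eq:case3}.

Otherwise the $n_i$ lie on an arc of length $O(\vartheta)$ of a circle, which is not a great circle. Three of them lie on a fraction $O(M^{-1/7})$ of this arc. They span a triangle with sides $O(\vartheta M^{-1/7})$ and area $O(\vartheta^2M^{-3/7})$. Their classes and the polarization are linearly independent, so
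\[
D^{1/2}\ll\delta^2(M/\delta)^3\vartheta^2M^{-3/7},\qquad\delta\ll M^{2-2/7}\vartheta^2 .
\]
These bounds again give \eqref{eq:case3}.
\end{proof}

\subsection{The sum of the depths}

\begin{corollary}\label{cor:depth}
In each chart, with $n_0=\sqrt{\log M}$, we have
\[
\sum_{e\in\calE(M),\ \mu(e)>n_0}\mu(e)\ll M^6\exp(-cn_0).
\]
\end{corollary}
\begin{proof}
Fix a small $\eps$, and let $C$ be as in Corollary \ref{cor:clusters}. The terms with $\mu(e)\le C\log M$ are covered by Lemma \ref{lem:moderate}.

Let $n\ge C\log M$, and consider a class of size $N$ in Corollary \ref{cor:clusters}. If $N<M^{99/100}$, apply Lemma \ref{lem:liouville} to a cycle $Z(\ell)$ through $B$ with $\ell\le2M$. This gives $Nn\ll M^{5.99+\eps}$. Otherwise, identify $\bbC_w$ with $\bbC$ as a field and apply the lemma to the variety of Proposition \ref{prop:many}. This gives
\[
Nn\ll M^{6+\eps}N\vartheta^6=M^{6+6/35+\eps}N^{-1/5}\ll M^{5.99}.
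\]
Hence $\#\{e:\mu(e)>n\}\ll M^{5.995}/n$. In particular $\mu(e)\ll M^6$, and integration over $n$ bounds the remaining terms by $O(M^{5.995}\log M)$.
\end{proof}

\section{Local heights and proof of the main theorem}\label{sec:local}

It remains to bound $I_w(\ell)$ in terms of the depths $\mu(e)$. At an archimedean place we must also allow for the Hecke translates of $X$ to approach the boundary of $\calA_3$. We take $\ell$ large, so that $w\nmid\ell$.

\subsection{The Green function on a sheet}
The cover $X_\ell\to X$ splits over each chart and each tube, with sheets indexed by the subgroups $G$. Let $\calC_G$ be the set of rational projectors in $\calC$ that are integral for $A'=A/G$. This means that they preserve its homology lattice $\Lambda'$ if $w$ is archimedean, and that they lie in $\End(A'_b)$ if $w$ is finite. In the first case put $h_G=1+\lambda^{-2}$, where $\lambda$ is the length of a shortest vector of $\Lambda'$ in the Hodge metric of $A'$ at the centre of the chart. In the second case put $h_G=1$.

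\begin{lemma}\label{lem:loj}
On the sheet indexed by $G$ we have $u_w\ge-C$ and
\[
u_w\ll h_G+\max_{e\in\calC_G}\log^+(1/d_e),
\]
where an empty maximum is zero. For finite $w$ this holds uniformly over all tubes.
\end{lemma}
\begin{proof}
The lower bound holds because the $F_i$ are cusp forms with bounded denominators.

Let $w\mid p$, and let $\mathcal I$ be the ideal of the product locus in $\calA_3$ over $\bbZ_p$. By Igusa's theorem and the Nullstellensatz, $(p\mathcal I)^a\subset(F_1,F_2)$ for some $a$. The formal branches of the product locus at $A'_b$ are indexed by $\calC_G$, and there are at most three. The upper bound follows.

Let $w$ be archimedean. We work on a smooth toroidal compactification of a level cover of $\calA_3$, with normal crossings boundary. For a smooth metric on it, let $r_1$ and $r_2$ be the distances to the boundary and to the product locus. The Hodge metric has at worst logarithmic singularities, so \L ojasiewicz's inequality gives $u_w\ll1+\log^+(1/\min(r_1,r_2))$.

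In boundary coordinates $q_i$, the period matrix satisfies $\mathrm{Im}\,\tau\gg1+N_i\log(1/|q_i|)$ for non-zero, integral, positive semidefinite matrices $N_i$. A fixed integral vector in the image of $N_i$ therefore has squared length $O(1/\log(1/|q_i|))$. Hence $\log^+(1/r_1)\ll h_G$, which proves the bound when $r_2\gg r_1^2$. The invariant metric is dominated by the Poincar\'e metric near the boundary \cite{Mumford}. So in the remaining case the invariant distance to the product locus is $O(r_2/r_1)=O(r_2^{1/2})$, and the bound follows again.
\end{proof}

\begin{lemma}\label{lem:sheets}
\begin{enumerate}[(a)]
\item We have $\#\calC_G\ll h_G^{36}$ and $\sum_Gh_G^2\ll\ell^6$.
\item Every $e\in\calC_G$ has degree $1$ or $\ell$. A projector of degree $\ell$ lies in at most $\ell+1$ of the sets $\calC_G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) needs proof only for archimedean $w$. Since $\Lambda'$ is self-dual, non-zero elements of $\End(\Lambda')$ have norm $\gg1/h_G$. As $\calC$ is bounded, this gives the first estimate. The lattice $\Lambda'$ is isometric to $\ell^{-1/2}\{v\in\Lambda:v\bmod\ell\in G\}$, and each $v\notin\ell\Lambda$ reduces into $O(\ell^3)$ of the groups $G$. Hence
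\[
\sum_Gh_G^2\ll\ell^6+\ell^3\sum_{0<|v|^2\le\ell}\ell^2|v|^{-4}\ll\ell^6.
\]

For (b), let $\Lambda\subset\Lambda'\subset\ell^{-1}\Lambda$ now denote the $\ell$-adic Tate modules. These inclusions show that $\ell e$ is integral for $A$. If $e$ has degree $\ell$, then $\Lambda'$ contains $e\Lambda\oplus(1-e)\Lambda$. On this lattice, $\ell$ times the symplectic form has type $(1,1,\ell)$. So it has $\ell+1$ self-dual overlattices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:heights}(b)}
Consider one sheet over one chart. In a suitable frame, $u_w$ differs by $O(1)$ from $-\log\max_i|F_i|$, and it is bounded below on $\Delta^+$.

Suppose $w$ is archimedean, and let $\Delta_r$ be a disc of radius $r\le1$ centred in $\Delta$. By Lemmas \ref{lem:charts}(a) and \ref{lem:sheets}(a), there is $t\in\Delta_r\cap\Delta$ with $d_e(t)\gg(r/h_G)^C$ for all $e\in\calC_G$. The Poisson--Jensen formula at $t$ and Lemma \ref{lem:loj} give
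\begin{equation}\label{eq:jensen}
\nu_w(\Delta_r)\log(2/r)\ll h_G+\log(1/r).
\end{equation}
In particular $\nu_w(\Delta)\ll h_G$. If $w$ is finite, the same argument for the pair $\Delta\subset\Delta^+$ gives $\nu_w(\Delta)\ll1$.

Let $n_0=\sqrt{\log M}$ and $T=h_G+n_0$, and let $C$ be large. At a point of $\Delta$ where $d_e\ge\exp(-CT)$ for all $e\in\calC_G$, we have $u_w\ll T$. At any other point, let $e\in\calC_G$ minimize $d_e$. Then $\mu(e)>n_0$ and $u_w\ll\mu(e)$, and the point is within $\exp(-T)$ of $T_e$. For a given $e$, such points have total mass $O(1)$. This follows from \eqref{eq:jensen} if $w$ is archimedean, and from $\nu_w(\Delta)\ll1$ if $w$ is finite. In the latter case, the bounds for $u_w$ extend to Berkovich points by continuity. Therefore
\[
\int_\Delta u_w\,d\nu_w\ll h_G(h_G+n_0)+\sum_{e\in\calC_G,\ \mu(e)>n_0}\mu(e).
\]

There are finitely many projectors of degree one in $\calC$, and they have finite depth by \eqref{eq:simple}. So they do not occur in this sum when $M$ is large. If $w$ is finite, then $u_w\ll1$ outside the charts by Lemmas \ref{lem:charts}(b) and \ref{lem:loj}, and that region contributes $O(\ell^6)$. We now sum over charts, sheets and primes, using Lemma \ref{lem:sheets} and Corollary \ref{cor:depth}:
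\[
\sum_{M\le\ell\le2M}I_w(\ell)\ll\frac{M^7n_0}{\log M}+M^7\exp(-cn_0)\ll\frac{M^7}{\sqrt{\log M}}.
\]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that non-simple fibres occur in only finitely many positive characteristics. Then \eqref{eq:simple} holds. By spreading out Igusa's theorem, for almost all $p$ the forms $F_1,F_2$ are integral at $p$ and their common zeros modulo $p$ are products. Each fibre of $A'$ is isogenous to a fibre of $A$. So there is a finite set of places, independent of $\ell$, outside which $u_w=0$.

Sum the inequality of Theorem \ref{thm:heights}(a) over $\ell\in\calP\cap[M,2M]$, and apply Theorem \ref{thm:heights}(b) at these finitely many places. The primes outside $\calP$ can be discarded because $I_w(\ell)\ge-C\ell^6$. We obtain $M^7\ll M^7/\sqrt{\log M}$, which is false for large $M$. \qed

\end{document}
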